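\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\del}{\partial}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Rigidity and finiteness for bundles over $S^1$]{Smooth rigidity and finiteness for 3--manifold bundles over $S^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed orientable smooth 4--manifold that fibers over $S^1$. Koenig showed how to draw a trisection diagram of $X$ from any one fibration, but $X$ may have infinitely many fibrations, with unrelated fibers. We study how many smooth manifolds arise in this way from a single fundamental group. We prove that the number is always finite. If $X$ is aspherical we prove that the number is one, and that every isomorphism of fundamental groups is induced by a diffeomorphism. Thus there is no infinite exotic family of 3--manifold bundles over $S^1$, and the smooth Borel conjecture, which is false for 4--manifolds in general, holds among these bundles.
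\end{abstract}

\maketitle

\section{Introduction}
In this paper a \emph{bundle} is a closed, connected, orientable, smooth 4--manifold $X$ that fibers smoothly over $S^1$. Equivalently, $X$ is the mapping torus of an orientation preserving diffeomorphism $\varphi$ of a closed, connected, orientable 3--manifold $M$. The fibration is not part of the structure. We write $G=\pi_1(X)$ and regard classes in $H^1(X;\R)$ as homomorphisms $G\to\R$. An integral class is \emph{fibered} if it is induced by a fibration over $S^1$, that is, if it contains a closed 1--form without zeros. The class of the fibration with fiber $M$ is always called $\theta$.

Gay and Kirby proved that two trisections describe the same smooth 4--manifold exactly when they become diffeomorphic after stabilization, and bundles were among their first examples \cite{GK}. Koenig turned a genus $g$ Heegaard surface of $M$ that is invariant under $\varphi$ into an explicit trisection diagram of $X$ of genus $3g+1$ \cite{Koenig}. This gives a large supply of diagrams, and one would like to know when two of them describe the same manifold. In particular, can the construction produce infinitely many smooth structures on one topological manifold? We show that it cannot.

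\begin{thm}\label{main}\ 
\begin{enumerate}
\item Let $X$ and $X'$ be bundles, with $X$ aspherical. Then every isomorphism $\pi_1(X)\to\pi_1(X')$ is induced by a diffeomorphism.
\item For every group $G$, there are only finitely many diffeomorphism classes of bundles with fundamental group $G$.
\end{enumerate}
\end{thm}

The second statement makes no assumption on the fibers. The theorem of Gay and Kirby translates both statements into the language of trisections.

\begin{cor}
The trisections of bundles with a given fundamental group fall into finitely many classes under stabilization and diffeomorphism. For an aspherical bundle there is one class, so among such bundles the trisection genus depends only on the fundamental group.
\end{cor}

\begin{rem}
If the isomorphism carries one fiber subgroup to the other, then Theorem \ref{main} is a statement about 3--manifolds, and is well known. The point is that it need not do so. When $b_1(G)\geq 2$, the group has infinitely many fiber subgroups, and each can be used to build a smooth mapping torus. We have to compare these manifolds without an $s$--cobordism theorem.
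\end{rem}

Some hypothesis like fibering is needed. Davis, Hayden, Huang, Ruberman and Sunukjian found closed aspherical 4--manifolds that are homeomorphic but not diffeomorphic \cite{DHHRS}, and Weinberger showed that the high dimensional fibering theorem fails in dimension four \cite{Weinberger}. Hillman characterized mapping tori up to homotopy equivalence and studied the geometric ones \cite{Hillman}. Smooth rigidity was known for infra-solvmanifolds \cite{Baues} and for the graph manifolds of Frigerio, Lafont and Sisto \cite{FLS}, and both classes contain some of the manifolds in part (1).

Our method is to change the fibration of one manifold until it matches that of the other. This requires four dimensional analogues of theorems of Stallings \cite{Stallings} and Thurston \cite{Thurston}. For an irreducible fiber we build the new fibration piece by piece, following the algebraic criterion of Cashen and Levitt for graphs of groups \cite{CL}. For a reducible fiber we present $X$ as a boundary component of a five dimensional 2--handlebody and slide handles, in the manner of Andrews and Curtis \cite{AC}. The slides are found using train tracks. Here we adapt an idea of Dowdall, Kapovich and Leininger, who identified the cone of cross sections of a train track semiflow with a component of the Bieri--Neumann--Strebel invariant of a free-by-cyclic group \cite{DKL}. Finiteness ultimately comes from Kielak's Newton polytopes \cite{Kielak}.

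For reducible fibers we obtain finiteness but not uniqueness. The last section explains what is missing.

\section{The Main Theorem}
Let $G$ be finitely generated. Its Bieri--Neumann--Strebel invariant $\Sigma(G)$ is the set of nonzero $\psi\colon G\to\R$ for which the elements with $\psi\geq0$ span a connected subgraph of a Cayley graph. Put
\[
\A(G)=\Sigma(G)\cap-\Sigma(G).
\]
This set is open and invariant under scaling, and a nonzero integral class lies in it if and only if its kernel is finitely generated \cite{BNS}. We deduce Theorem \ref{main} from the following proposition, which is proved in the next section.

\begin{prop}\label{refiber}
Let $X$ be a bundle with fiber $M$ and fundamental group $G$.
\begin{enumerate}
\item If $M$ is irreducible, every integral class in $\A(G)$ is fibered.
\item In general $\A(G)$ has finitely many components, and every integral class in the component of $\theta$ is fibered.
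\end{enumerate}
\end{prop}

We also use the following consequences of geometrization for closed orientable 3--manifolds; see \cite{AFW,Survey,HW,McC90}.
\begin{itemize}
\item Asphericity depends only on the fundamental group. Every isomorphism between the fundamental groups of two aspherical manifolds is induced by a diffeomorphism, and homotopic diffeomorphisms between such manifolds are isotopic.
\item Only finitely many manifolds have a given fundamental group. For each of them, the map $\pi_0\mathrm{Diff}(M)\to\mathrm{Out}(\pi_1M)$ has finite kernel and its image has finite index.
\end{itemize}

\smallskip
\noindent\textit{Case 1: $X$ is aspherical}

Let $\Lambda\colon\pi_1(X)\to\pi_1(X')$ be an isomorphism, and let $X'$ have fiber $M'$ and fibered class $\theta'$. The class $\theta'\circ\Lambda$ has finitely generated kernel. By Proposition \ref{refiber}(1) it is fibered, so we may change the fibration of $X$ and assume that $\theta=\theta'\circ\Lambda$. The restriction of $\Lambda$ to $\pi_1(M)$ is then induced by a diffeomorphism $M\to M'$. After this identification the two monodromies induce the same outer automorphism, so they are isotopic. An isotopy gives a diffeomorphism $X\to X'$.

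The induced isomorphism agrees with $\Lambda$ on $\pi_1(M)$ and on the quotient $\Z$. The two therefore differ on the stable letter by a central element $c$ of $\pi_1(M')$. If $c\neq1$, then $M'$ is Seifert fibered and $c$ is the class of an orbit of a circle action. Composing our isotopy with that loop of diffeomorphisms removes the difference. This proves part (1).

\smallskip
\noindent\textit{Case 2: $X$ is arbitrary}

We may assume that $G$ is the fundamental group of some bundle. By Proposition \ref{refiber}(2) we can choose primitive integral classes $\psi_1,\dots,\psi_m$, one in each component of $\A(G)$. Let $X$ be any bundle with $\pi_1(X)=G$. Its class $\theta$ lies in one of these components, so some $\psi_i$ is fibered on $X$.

The corresponding fiber is a 3--manifold with an identification of its fundamental group with $\ker\psi_i$. There are finitely many such marked manifolds up to diffeomorphism. The pair $(G,\psi_i)$ determines the outer automorphism induced by the monodromy, so for each marked manifold there are finitely many possible monodromies up to isotopy. Hence there are finitely many possibilities for $X$. This proves part (2).

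\section{The fibrations}
We now prove Proposition \ref{refiber}. We will use these standard properties of $\A$; see \cite{BNS,Strebel}.
\begin{enumerate}
\item[(A1)] A nonzero class $\psi$ lies in $\A(G)$ if $G$ is virtually polycyclic or if $\psi$ is nonzero on the center of $G$. Membership in $\A$ is unchanged by passing to a finite index subgroup, or to the quotient by a finitely generated normal subgroup on which $\psi$ vanishes.
\item[(A2)] If $Y$ is a compact, orientable, irreducible 3--manifold, then $\A(\pi_1Y)$ is a finite union of convex sets, and its integral classes are fibered \cite{Stallings,Thurston}.
\item[(A3)] Let $R_\psi$ be the Novikov ring of formal integral combinations of elements of $G$ having finitely many terms with $\psi\leq c$ for each $c$. Let $H\leq G$ be finitely generated with $\psi|_H\neq0$. Then $H_0(H;R_{\pm\psi})=0$, and $\psi|_H\in\A(H)$ if and only if $H_1(H;R_{\pm\psi})=0$ for both signs.
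\end{enumerate}
For $H=G$, statement (A3) is Sikorav's theorem \cite{Sikorav}; see also \cite{Kielak}. The general case follows from it. In one direction, the Novikov ring of $H$ is a direct summand of $R_\psi$ as an $H$--module. In the other, vanishing of $H_0$ and $H_1$ for a free complex is preserved by extension of scalars.

\begin{lem}\label{tree}
Suppose that $G$ acts minimally on a tree $T$, and that an integral class $\psi\in\A(G)$ vanishes on the stabilizer of an edge. Then $T$ is a line on which $\ker\psi$ acts trivially.
\end{lem}
\begin{proof}
If the finitely generated group $\ker\psi$ has no fixed point, then it acts cocompactly on a unique minimal subtree. By normality this subtree is $T$. But the $G$--orbit of the given edge consists of infinitely many orbits of $\ker\psi$, a contradiction. So $\ker\psi$ has a fixed point, and by normality it fixes $T$. Then $\Z$ acts minimally on $T$, which must be a line.
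\end{proof}

\smallskip
\noindent\textit{Case 1: $M$ is irreducible}

If $\pi_1(M)$ is finite, then every class is a multiple of $\theta$ and there is nothing to prove. If it is infinite and virtually polycyclic, we regard $M$ as a single piece. Otherwise we cut $M$ along two parallel copies of each JSJ torus, and isotope $\varphi$ to preserve this family of tori. This cuts $X$ along two-sided, $\pi_1$--injective torus bundles $E$ into \emph{blocks} $B$. Each block is the mapping torus of the return map on a piece $Y$ of $M$. There are three kinds of piece.

\begin{itemize}
\item The group $\pi_1(Y)$ is virtually polycyclic. Then so is $\pi_1(B)$.
\item The interior of $Y$ is hyperbolic. The return map is isotopic to a map of finite order, so the suspension flow fibers $B$ by circles. The base is a 3--orbifold $O$ finitely covered by $Y$.
\item The piece $Y$ is Seifert fibered over a hyperbolic 2--orbifold. The return map is isotopic to a fiber preserving map, so again $B$ is fibered by circles. The base $O$ is a mapping torus of the 2--orbifold.
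\end{itemize}
In the last two situations, let $z\in\pi_1(B)$ be the class of a regular circle fiber. Then $\pi_1(B)/\langle z\rangle$ is the orbifold fundamental group of $O$, and $O$ has a finite regular cover $\widehat O$ that is an orientable aspherical 3--manifold.

Suppose that a real class $\psi$ is nonzero on every $\pi_1(E)$. By (A1) and (A3), both $H_0$ and $H_1$ of each $E$ vanish with coefficients in $R_{\pm\psi}$. The Mayer--Vietoris sequence gives
\begin{equation}\label{blocks}
\psi\in\A(G)\quad\Longleftrightarrow\quad \psi|_B\in\A(\pi_1B)\ \text{ for every block }B.
\end{equation}
By (A1) and (A2), each $\A(\pi_1B)$ is a finite union of convex sets. For later use, we record the consequence:
\begin{equation}\label{convex}
\parbox{0.82\textwidth}{the classes in $\A(G)$ that are nonzero on every $\pi_1(E)$ form a finite union of convex sets, and $\theta$ is one of these classes.}
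\end{equation}

Now let $\psi\in\A(G)$ be integral. If there are any tori, the dual tree is minimal, and it is not a line because some piece has a group that is not virtually polycyclic. Lemma \ref{tree} shows that $\psi$ is nonzero on every $\pi_1(E)$, so \eqref{blocks} applies. We claim that $\psi|_B$ contains a closed form that has no zeros and whose restriction to $\del B$ has no zeros.

Suppose first that $\pi_1(Y)$ is virtually polycyclic. If $\psi|_Y=0$, we use a multiple of $d\theta$. Otherwise $\psi|_Y$ is fibered by (A1) and (A2); let $\alpha$ be the form defined by a fibration. The return map preserves the class of $\alpha$. Cohomologous fibrations of $Y$ are isotopic \cite{Waldhausen}, so we may assume that it preserves $\alpha$ itself. Then $\alpha+c\,d\theta$ is the required form for a suitable constant $c$.

Suppose next that $B$ is fibered by circles and $\psi(z)\neq0$. Then $z$ is not conjugate to its inverse, so the fibers are the orbits of a circle action. Average any closed form in the class over this action. The result takes the constant value $\psi(z)$ on the generating vector field, which is tangent to $\del B$.

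Finally suppose that $\psi(z)=0$. By (A1) and (A2), $\psi$ determines a fibered class on $\widehat O$, which is invariant under the deck group. Such a class is represented by an invariant fibration. Indeed, the translates of a least area fiber for an invariant metric are disjoint or equal \cite{FHS}, the regions between them are products \cite{Waldhausen}, and these regions have invariant product structures \cite[Theorem 8.1]{MS}; compare \cite{EL}. The invariant form descends to $O$ and pulls back to the required form on $B$. This proves the claim.

It remains to glue. Each $E$ receives two cohomologous closed forms without zeros, one from each side. They are isotopic \cite{LB}, so after an isotopy supported in a collar they agree; call the common form $\eta$. Using collars tangent to the kernels of the forms, we obtain a closed form on $X$ without zeros that equals $\eta$ on a neighborhood $E\times[0,1]$. Its class agrees with $\psi$ on every block, so the difference is a linear combination of the classes dual to the hypersurfaces $E$. We correct it by replacing each $\eta$ by $\eta+c_E\,d\beta$, where $\beta\colon[0,1]\to[0,1]$ is $0$ near $0$ and $1$ near $1$. This creates no zeros. Hence $\psi$ is fibered, and Proposition \ref{refiber}(1) is proved.

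\smallskip
\noindent\textit{Case 2: $M$ is arbitrary}

We first replace $X$ by a relative 2--complex. Let $Z$ be a closed oriented 4--manifold, possibly empty or disconnected, and let $K$ be a connected space obtained from $Z$ by attaching finitely many cells of dimension at most two. A \emph{thickening} of $K$ is an oriented 5--manifold obtained by attaching corresponding handles to $Z\times[0,1]$ along $Z\times\{1\}$. Its \emph{outer boundary} is the part of its boundary other than $Z\times\{0\}$. The dual handles have index at least three, so the outer boundary has fundamental group $\pi_1(K)$. Homotopic links in a 4--manifold are isotopic. A thickening is therefore determined by $K$ and the choice of one of two framings for each 2--handle.

We say that $K$ \emph{deforms} to $K'$ if they are related by the following moves, which leave $Z$ alone.
\begin{itemize}
\item Slide an end of a 1--cell through $Z$ and the other 1--cells, or homotope the attaching map of a 2--cell in the complement of that cell.
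\item Create or cancel a complementary pair of cells of dimensions $0$ and $1$, or of dimensions $1$ and $2$.
\end{itemize}
Each move is realized by handle slides or by a handle cancellation, again because homotopy implies isotopy for the attaching circles. Thus every thickening of $K$ is diffeomorphic to a thickening of $K'$, compatibly with the identification of fundamental groups. Also, a deformation of a subcomplex extends to a deformation of the whole complex.

A \emph{relative graph} $L$ is obtained by attaching finitely many 0--cells and 1--cells to a closed oriented 3--manifold $P$ whose components $P_1,\dots,P_k$ are irreducible and not $S^3$. We allow $k=0$. If $L$ is connected, then
\[
\pi_1(L)=A_1*\cdots*A_k*F_r,\qquad A_i=\pi_1(P_i),
\]
and we call $k+r$ its \emph{Kurosh rank}. Let $f\colon L\to L$ restrict to an orientation preserving diffeomorphism $\rho$ of $P$. Its mapping torus $T_f$ is a 2--complex relative to the 4--manifold $Z=T_\rho$. If $L$ is connected and $f$ induces an automorphism of $\pi_1(L)$, we call $T_f$ a \emph{model} for the class of its projection to $S^1$.

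A homotopy of $f$ relative to $P$ deforms $T_f$. In addition, suppose that $\alpha\colon L\to L'$ and $\beta\colon L'\to L$ restrict to orientation preserving diffeomorphisms between the 3--manifolds. Then
\begin{equation}\label{shift}
T_{\beta\alpha}\ \text{ deforms to }\ T_{\alpha\beta}.
\end{equation}
To see this, take the union of the two mapping cylinders, and cancel the cells of either $L'$ or $L$ against their own cylinders.

\begin{lem}\label{models}
Every bundle is the outer boundary of a thickening of a model for $\theta$. Conversely, the class of a model is fibered on the outer boundary of each of its thickenings.
\end{lem}
\begin{proof}
Let $P$ be the disjoint union of the irreducible prime summands of $M$. Build a 4--manifold $W$ from $P\times[0,1]$ and a 0--handle by adding one 1--handle for each prime summand, so that $\del W=-P\sqcup M$. The orientation preserving mapping class group of $M$ is generated by diffeomorphisms supported in the summands, sphere twists, interchanges of summands, spins of $S^1\times S^2$ summands, and slides \cite{McC86}. All of these extend over $W$. Those supported in an irreducible summand extend as products, twists about the belt spheres extend by twisting the 1--handles, and the others are obtained by moving the feet of the 1--handles. So $\varphi$ extends over $W$. The mapping torus of the extension has a $j$--handle and a $(j+1)$--handle for each $j$--handle of $W$, and is a thickening of a model.

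Conversely, let $T_f$ be a model. By \eqref{shift} we may assume that $L$ is the spine of such a manifold $W$. It consists of a base vertex, which we may assume is fixed by $f$, an arc to each $P_i$, and $r$ loops. We claim that $f$ is induced, up to homotopy relative to $P$, by an orientation preserving diffeomorphism of $W$. Some diffeomorphism of $W$ extends $\rho$, so it is enough to treat the case where $\rho$ is the identity.

By the theorem of Fouxe-Rabinovitch \cite{Gilbert}, an automorphism of $\pi_1(L)$ that preserves the conjugacy class of each $A_i$ is a product of partial conjugations of the $A_i$ and Nielsen moves on the free generators, composed with automorphisms of the $A_i$. The partial conjugations and Nielsen moves are realized by moving feet of 1--handles. After undoing them, $f$ fixes the loops and changes the $i$th arc by an element that normalizes $A_i$, and hence lies in $A_i$. This change is realized by dragging the foot of the $i$th 1--handle around a loop in $P_i$. The claim follows.

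The mapping torus of this diffeomorphism is a thickening of $T_f$ whose outer boundary fibers. Twisting one 1--handle of $W$ by the nontrivial loop in $SO(3)$ changes the framing of the corresponding 2--handle and nothing else. So every thickening arises in this way.
\end{proof}

It therefore suffices to deform a model for $\theta$ to a model for $\psi$. The next lemma shows that it is enough to reach the mapping torus of an arbitrary map.

\begin{lem}\label{stable}
Suppose that $L$ is connected and that the kernel of $\pi_1(T_f)\to\Z$ is finitely generated. Then $T_f$ deforms to a model for the same class.
\end{lem}
\begin{proof}
We may assume that $f$ fixes a base vertex, and we also write $f$ for the induced endomorphism of $\pi=\pi_1(L)$. The kernel is the direct limit of $\pi$ under $f$. Since it is finitely generated, $\pi$ maps onto it. Applying this to a finite generating set gives an $n\geq0$ with
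\[
f^n(\pi)=f^{n+1}(\pi)=:Q.
\]
The group $Q$ is finitely generated and residually finite, hence Hopfian. So $f|_Q$ is an automorphism, and $p=(f^n|_Q)^{-1}f^n$ is a retraction of $\pi$ onto $Q$. If $n=0$ we are done. Otherwise we show how to lower $n$.

Each $f^n(A_i)$ is conjugate to one of the free factors $A_j$, so it is malnormal in $\pi$. Suppose that $gag^{-1}\in Q$ with $1\neq a\in f^n(A_i)$. Applying $p$ shows that $p(g)^{-1}g$ centralizes $a$. Thus $p(g)^{-1}g\in f^n(A_i)$, and so $g\in Q$.

Let $H=\{x\in\pi: f^{n-1}(x)\in Q\}$, which contains $f(\pi)$. By the last paragraph, if $H$ meets $gf(A_i)g^{-1}$ nontrivially, then $g\in H$. The Kurosh subgroup theorem now writes $H$ as the free product of a free group and one $H$--conjugate of each $f(A_i)$. Discard all but finitely many of the free generators, keeping enough of them that the resulting subgroup $H_0$ contains $f(\pi)$ and the conjugating elements.

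Lift $f$ to the cover of $L$ corresponding to $H_0$. The lift embeds $P$. Attach a base vertex, arcs and loops to this copy of $P$, to obtain a relative graph $L'$ that maps to the cover by an isomorphism on $\pi_1$. Since $L$ is one dimensional relative to $P$, the map $f$ factors up to homotopy relative to $P$ as $\beta\alpha$, with $\alpha\colon L\to L'$ and $\beta\colon L'\to L$. The map $\alpha\beta$ induces $f|_{H_0}$. Since $Q\leq H_0\leq H$, we have $f^{n-1}(H_0)=f^n(H_0)=Q$. The lemma follows from \eqref{shift} and induction on $n$.
\end{proof}

Next we compare $\A(G)$ with the invariants of subcomplexes.

\begin{lem}\label{matrix}
Let $K$ be a model with fundamental group $G$. Suppose that $K$ is obtained by attaching equally many 1--cells and 2--cells to a subcomplex $K_0$ with $\pi_1$--injective components $K_j$. Then there is a finite union $U$ of convex subsets of $H^1(G;\R)$ with the following property. A class $\psi$ that is nonzero on every $\pi_1(K_j)$ lies in $\A(G)$ if and only if $\psi\in U$ and $\psi|_{K_j}\in\A(\pi_1K_j)$ for all $j$.
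\end{lem}
\begin{proof}
The relative chain complex of $(K,K_0)$ is a square matrix $J$ over $\Z G$. We claim that $J$ is bijective over $R_\psi$ whenever it is surjective, and that the classes for which this happens form a finite union of convex sets.

The group $G$ is an extension of a 3--manifold group by $\Z$. It is virtually torsion free. After passing to a finite index subgroup and replacing $J$ by a larger matrix, we may prove the claim with $G$ torsion free. By \cite{KL}, $G$ lies in Linnell's class $\mathcal C$. Let $V$ be its maximal free abelian quotient, with kernel $C$. Linnell's theorem \cite{Linnell} embeds $\Z C$ in a skew field $\K$ and $\Z G$ in a twisted group ring $\K V$. The ring $R_\psi$ consists of those elements of the $\psi$--Novikov completion of $\K V$ whose coefficients lie in $\Z C$. This completion is contained in a Malcev--Neumann skew field, so a one-sided inverse of $J$ is two-sided and unique.

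Kielak associates to $J$ a polytope, possibly empty, such that $J$ is invertible over the $\psi$--completion of $\K V$ if and only if $\psi$ attains its minimum on the polytope at a single vertex \cite[Section 3]{Kielak}. These classes form finitely many open convex cones. The inverse, viewed as a formal series, is locally constant in $\psi$. Indeed, a finite truncation $J_0$ of the inverse satisfies $JJ_0=I-S$ with $\psi$ positive on the support of $S$, and then $J_0\sum_{i\geq0}S^i$ is the inverse for all nearby classes. So the condition that its coefficients lie in $\Z C$ is locally constant too. This proves the claim.

Let $U$ be the set of classes for which $J$ is invertible over both $R_\psi$ and $R_{-\psi}$. With either of these coefficient rings, the exact sequence of the pair reads
\[
\ker J\to H_1(K_0)\to H_1(K)\to\operatorname{coker}J\to H_0(K_0)=0.
\]
The lemma follows from the claim and (A3).
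\end{proof}

We can already see that $\A(G)$ has finitely many components. Take a model for $\theta$ whose only vertex outside $P$ is fixed, and let $K_0$ be the union of $Z$ and the circle through this vertex. Consider the classes in $\A(G)$ that are nonzero on this circle, on every component of $Z$, and on every torus bundle $E\subset Z$ from Case 1. By Lemma \ref{matrix} and \eqref{convex}, they form a finite union of convex sets. Since $\theta$ is such a class, we have only excluded finitely many proper linear subspaces. So these classes are dense in the open set $\A(G)$, which therefore has finitely many components.

It remains to construct the deformation. Let $K=T_f$ be a model for $\theta$, let $G=\pi_1(K)$, and suppose that $N=\pi_1(L)$ has Kurosh rank at least two. Every outer automorphism of $N$ has a relative train track representative on a minimal graph of groups with trivial edge groups and nontrivial vertex groups $A_1,\dots,A_k$ \cite{BH,CT,Lyman}. By \eqref{shift} we may assume that $f$ is such a representative. Let $L_0$ be the union of $P$, the vertices, and all strata except the top one. Collapsing the components of the preimage of $L_0$ in the universal cover of $L$ gives a minimal $N$--tree $T$ with trivial edge stabilizers. The relative train track conditions imply that the induced map of $T$ has an irreducible transition matrix and that all of its iterates are injective on each edge.

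The noncontractible components of $L_0$ carry a system of proper free factors of $N$. The image of this system is carried by the system itself, and has the same number of factors and the same total Kurosh rank, so the two are equal. Hence $f$ permutes these components and induces isomorphisms between their groups. Let $K_0$ be the mapping torus of $f|_{L_0}$. Its components $K_j$ are $\pi_1$--injective. Cancelling the cylinders on all but one periodic component of $L_0$ in $K_j$ deforms $K_j$ to a model of smaller Kurosh rank. The rest of $K$ consists of a 1--cell $e$ and a 2--cell $D_e$ for each edge $e$ of the top stratum.

From now on an \emph{edge} is a lift of one of these 1--cells to the universal cover $\widetilde K$. The lifts of $L$ give a sequence of copies of $T$, and $f$ induces a $G$--equivariant map $F$ from each copy to the next. Write $e\to e'$ if $e'$ occurs in the path $F(e)$. A \emph{cycle} is a nonempty chain $e\to\cdots\to ge$, and we call $g\in G$ its \emph{holonomy}. We choose signs so that $\theta(g)$ is the length of the chain. A class is \emph{positive}, or \emph{nonnegative}, if it is so on the holonomy of every cycle.

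There are finitely many orbits of edges, so these conditions amount to finitely many linear inequalities, one for each simple cycle of the quotient directed graph. A weighted finite directed graph with no negative cycle has a potential, given by shortest path weights. Thus a nonnegative class $\psi$ admits a \emph{height function} $h$ on the set of edges, with
\[
h(ge)=h(e)+\psi(g),\qquad h(e')\geq h(e)\ \text{ whenever } e\to e'.
\]
If $\psi$ is positive and rational, we can take $h$ rational and the inequalities strict, by applying this to $\psi-\varepsilon\theta$ for a small rational $\varepsilon>0$.

A positive class is nonzero on each $\pi_1(K_j)$. To see this, choose a germ of an edge at a vertex that comes from $K_j$, and iterate $F$. Two of the resulting germs differ by an element of $G$. That element is the holonomy of a cycle and is conjugate into $\pi_1(K_j)$.

\begin{lem}\label{positive}
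A nonnegative class in $\A(G)$ is positive.
\end{lem}
\begin{proof}
Suppose that $\psi\in\A(G)$ is nonnegative and vanishes on the holonomy of a cycle. Then $\psi$ is not a multiple of $\theta$, so $\psi|_N\neq0$. Let $\lambda\geq1$ be the Perron--Frobenius eigenvalue of the transition matrix.

If $\lambda=1$, the matrix is a cyclic permutation and $F$ is an isomorphism of trees. Identifying the copies of $T$ by $F$ gives a minimal action of $G$ on $T$, and $\psi$ vanishes on the edge stabilizers. Since $\A(G)$ is open, it contains an integral class that also vanishes on them. By Lemma \ref{tree}, $G$ acts on $T$ through $\Z$. But $N$ acts freely on the edges, so $N$ is cyclic. This contradicts the assumption on its Kurosh rank.

Now let $\lambda>1$. Give the edges lengths $\ell(e)$ so that $F$ stretches each of them uniformly by $\lambda$. Then $F$ is $\lambda$--Lipschitz. Repeating the given cycle produces a chain $e_0\to e_1\to\cdots$ of edges of constant height, which we may take to be $0$. Fix a vertex $x$ in one of the trees and a finite generating set of $G$. For each generator $s$, suitable forward images of $x$ and $sx$ lie in the same tree, where they are joined by an edge path. Choose $r$ so that the edges in these finitely many paths all have height greater than $-r$.

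Suppose that $\psi(g_-),\psi(g_+)\geq r$ and that $g_-x$ and $g_+x$ lie in the same tree. Since $\psi\in\Sigma(G)$, the elements $g_-$ and $g_+$ are joined in the Cayley graph by a path on which $\psi\geq r$. Heights do not decrease under $F$. So for all large $j$, the vertices $F^j(g_-x)$ and $F^j(g_+x)$ are joined by a path of edges of positive height. In particular, no $e_i$ separates them. We will choose $g_\pm$ to contradict this.

The matrix is irreducible and $\lambda>1$, so some iterated image of an edge contains three translates of $e_0$. Translating the middle one to $e_0$ gives a path $e_-e_0e_+$ on which all iterates of $F$ are injective. Let $c=\min\{h(e_-),h(e_+)\}$. Since $\psi|_N\neq0$ and there are finitely many orbits of edges, there is a constant $D$ with the following property: each endpoint of an edge of height at least $c$ is within distance $D$ of a vertex $gx$ in the same tree with $\psi(g)\geq r$.

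Choose $i$ so that $\lambda^i\ell(e_\pm)>D$, and let $y_\pm$ be the endpoints of the path $F^i(e_-e_0e_+)$. The first and last edges of this path have height at least $c$. So there are vertices $g_\pm x$ within distance $D$ of $y_\pm$ with $\psi(g_\pm)\geq r$. For each $j$, the points $F^j(y_\pm)$ lie on opposite sides of $e_{i+j}$, at distance more than $\lambda^jD$ from it, while $F^j(g_\pm x)$ is within distance $\lambda^jD$ of $F^j(y_\pm)$. Hence $e_{i+j}$ separates $F^j(g_-x)$ from $F^j(g_+x)$ for every $j$, a contradiction.
\end{proof}

\begin{lem}\label{deform}
Let $K$ be a model for $\theta$, and let $\psi$ be a primitive integral class in the component of $\A(\pi_1K)$ that contains $\theta$. Then $K$ deforms to a model for $\psi$.
\end{lem}
\begin{proof}
We use induction on the Kurosh rank of $N$. If $N$ is trivial, then $\psi=\theta$. If $N=A_1$, then $K$ deforms to $Z$ and we apply Case 1. If $N=\Z$, then $K$ deforms to a Klein bottle, where $\psi=\theta$, or to a torus, where we change the basis of the 1--skeleton by slides.

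Otherwise put $K$ in the form described above, and join $\theta$ to $\psi$ by a path in $\A(G)$. Positivity is an open condition, nonnegativity is a closed condition, and $\theta$ is positive. By Lemma \ref{positive} the whole path is positive, and hence nonzero on each $\pi_1(K_j)$. By Lemma \ref{matrix} it restricts to a path in each $\A(\pi_1K_j)$. So by induction we may deform each $K_j$ to a model for the primitive class on the ray of $\psi|_{K_j}$. We extend these deformations over $K$. The boundary of $D_e$ still consists of $e$, the edges $e'$ with $e\to e'$, and paths in the preimage $\widetilde K_0$ of $K_0$.

Choose a positive integer $m$ and an integral height function $h$ for $m\psi$ such that, for some constant $b$,
\[
1\leq h(e')-h(e)\leq b\quad\text{whenever } e\to e'.
\]
After subdividing cylinders, $K_0$ is a mapping torus with class $m\psi|_{K_0}$, whose fiber is a possibly disconnected relative graph $L_0'$. Its projection to $S^1$ lifts to a real valued level function on $\widetilde K_0$ that is equivariant for $m\psi$. Each component of $\widetilde K_0$ is simply connected, and meets each integer level in a nonempty connected set. We perform the following steps equivariantly.

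\begin{enumerate}
\item Slide both ends of each edge $e$ through $\widetilde K_0$ into level $h(e)$. Put $e^0=e$.
\item For $i=1,\dots,b-1$, create a 1--cell $e^i$ and a complementary 2--cell. The ends of $e^i$ lie in level $h(e)-i$, in the same components of $\widetilde K_0$ as the ends of $e$. The 2--cell is a rectangle whose bottom is $e^i$, whose sides run up one level along the mapping cylinders, and whose top is a path in the next level that crosses $e^{i-1}$ once and otherwise lies in $\widetilde K_0$.
\item Homotope the boundary of $D_e$ across these rectangles, replacing each $e'$ by its copy in level $h(e)+1$. Then homotope the subpaths in $\widetilde K_0$ so that $D_e$ also becomes a rectangle, with bottom $e$ and with top in level $h(e)+1$.
\end{enumerate}
The result is the mapping torus of a self-map of the relative graph obtained from $L_0'$ by adding the images of the cells $e^i$. Its class is $m\psi$. Every component of this relative graph contains a component of $L_0'$, so the map permutes the components, and it does so cyclically since $K$ is connected. Cancel the cells of all components but one against their cylinders. We obtain a mapping torus with connected fiber and class $\psi$. Since $\ker\psi$ is finitely generated, Lemma \ref{stable} deforms it to a model for $\psi$.
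\end{proof}

By Lemma \ref{models}, $X$ is the outer boundary of a thickening of a model for $\theta$. If $\psi$ is a primitive class in the component of $\theta$, then Lemma \ref{deform} shows that the same 5--manifold is a thickening of a model for $\psi$. A second application of Lemma \ref{models} shows that $\psi$ is fibered on $X$, and so are its multiples. This completes the proof of Proposition \ref{refiber}, and with it the proof of Theorem \ref{main}.

\section{Further Questions}
When the fiber is reducible, our deformations never leave one component of $\A(G)$. This is the main obstacle to a classification.

\begin{question}\label{stallings}
If $X$ is a bundle, is every nonzero integral class with finitely generated kernel fibered?
\end{question}

For fiber $\#^rS^1\times S^2$, a positive answer would follow from the following special case of the generalized Andrews--Curtis conjecture.

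\begin{question}
Suppose that the mapping tori of two homotopy equivalences of finite graphs have isomorphic fundamental groups. Is every such isomorphism induced by a deformation of one mapping torus to the other?
\end{question}

Any of the fibrations given by Proposition \ref{refiber} can be used as input for Koenig's construction. The resulting trisections have a common stabilization, but our proof gives no control of its genus.

\begin{question}
Consider two trisections of a bundle that come from different fibrations. Can the genus of a common stabilization be bounded in terms of their genera?
\end{question}

\begin{question}
The trisection genus of an aspherical bundle is determined by its fundamental group $G$. Is it always $3\operatorname{rank}(G)-2$?
\end{question}

\end{document}
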